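\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\Ad}{Ad}
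\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\title{Orthogonal Complex Structures\\ on Compact Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to finite covers, all complex structures that are orthogonal for the metric of a compact Riemannian symmetric space. They exist only if every non-flat irreducible factor is a Hermitian symmetric space, an odd-dimensional sphere or a simple Lie group. Each of them is built from a finite sequence of holomorphic maps, as a torus fibration over a tower of flag bundles. In particular, every orthogonal complex structure on a compact simple Lie group is left or right invariant, while a product of two odd-dimensional spheres of dimensions at least three carries families of arbitrarily large dimension. The classification was previously known for inner symmetric spaces and for flat tori. The main tool is a holomorphic Gauss map, together with the pullback of a K\"ahler form along it.
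\end{abstract}

\noindent\emph{Mathematics Subject Classification:} 53C15; 53C35; 53C55; 32Q60

\section{Introduction}

An integrable almost complex structure on a Riemannian manifold is called an orthogonal complex structure if it preserves the metric. It is a basic problem to find all such structures for a given metric; see Salamon~\cite{Sal}, and also~\cite{Kh} and~\cite{WYZ1}. Blanchard~\cite{Bl} and LeBrun~\cite{L} showed that the round six-sphere has none. The next metrics to consider are those of the compact symmetric spaces.

For these the answer is known in two cases. Burstall, Mu\v{s}karov, Grantcharov and Rawnsley~\cite{BMGR}, building on~\cite{BR}, proved in 1993 that an \emph{inner} symmetric space $G/K$ of compact type, i.e., one with $\rank K=\rank G$, has an orthogonal complex structure only if it is Hermitian symmetric, and that the structure is then invariant. On flat tori, Borisov, Salamon and Viaclovsky~\cite{BSV} described non-constant examples, and the classification was obtained by Khan, Yang and Zheng~\cite{KYZ} in dimension six and recently by Wang, Yau and Zheng~\cite{WYZ2} in all dimensions. This leaves the outer spaces and the mixed products. Among them are the compact Lie groups and the products of odd spheres, which carry the classical non-K\"ahler structures of Samelson~\cite{Sam} and of Calabi and Eckmann~\cite{CE}. On groups, the Samelson structures are locally characterized by the additional condition that the Bismut connection is flat~\cite{WYZ1}. We know of no earlier classification without such a condition, even on $\SU(3)$ or $S^3\times S^3$.

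In this paper we solve the problem for every compact symmetric space, after passing to a finite cover which is the product of a flat torus and simply connected irreducible spaces. We show that each irreducible factor must be a Hermitian symmetric space, an odd sphere or a simple group. Each of these has standard torus fibrations over a flag manifold, such as the Hopf fibrations, and these depend on a holomorphic parameter. Start from a complex torus, and add the factors one at a time, letting the parameter of each factor depend holomorphically on the base constructed so far. At the end, let the complex structure of the torus fibers vary holomorphically as well. The result is an orthogonal complex structure, and there are no others, see Theorem~\ref{thm:main}.

It follows that on a compact simple Lie group every orthogonal complex structure is left or right invariant, see Corollary~\ref{cor:group}. This fails for semisimple groups: already $S^3\times S^3$ has a structure for each rational function of one variable, see Corollary~\ref{cor:spheres}. Spaces such as $\SU(5)/\SO(5)$, $\SU(6)/\Sp(3)$ and $E_6/F_4$ have no orthogonal complex structure, nor do their products with any compact symmetric space.

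The method comes from Wilson's treatment~\cite{W} of the six-sphere, which develops that of~\cite{L}. Wilson assigns to an almost complex structure on $S^6\subset\R^7$ a Gauss map, whose value is $T^{0,1}$ together with the normal direction. This map is holomorphic exactly when $T^{0,1}$ is closed under covariant differentiation, and the pullback of the K\"ahler form then contradicts $H^2(S^6)=0$. For a symmetric space we replace $\R^7$ by the Lie algebra of $G$, and the normal direction by $[T^{0,1},T^{0,1}]$. The Gauss map is again holomorphic, but in the outer case it is not an immersion. The same cohomological argument, applied on suitable submanifolds, now determines its fibers. The linear algebra which identifies the target goes back to Burstall and Rawnsley~\cite{BR}, and we use the theorem of~\cite{BMGR} for the inner factors.

The paper is arranged as follows. In Section~\ref{sec:int} we solve the algebraic condition that integrability imposes at each point. In Section~\ref{sec:gauss} we define the Gauss map and show that it is holomorphic if and only if the structure is integrable. In Section~\ref{sec:fibers} we find its fibers.

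In Section~\ref{sec:irr} we restrict to one irreducible factor. Homotopy groups exclude the outer spaces other than spheres and groups, and an intersection number determines the fibration on these two. In Section~\ref{sec:towers} we show that the factors can influence each other only in a triangular way, and we deduce the classification and its corollaries.

\section{Integrability}\label{sec:int}

Every compact connected symmetric space is finitely covered by a Riemannian product
\begin{equation}\label{eq:M}
M=M_0\times M_1\times\dots\times M_r,
\end{equation}
where $M_0$ is a flat torus, possibly a point, and $M_1,\dots,M_r$ are simply connected irreducible symmetric spaces of compact type~\cite{He}. Throughout, $M$ is such a product, of even dimension. For $i\geq1$ write $M_i=G_i/K_i$ with $G_i$ simply connected and $K_i$ connected. Let $G=M_0\times\prod G_i$ and $K=\prod K_i$, so that $M=G/K$, with base point $o$.

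The symmetry at $x\in M$ induces an involution $\theta_x$ of the Lie algebra $\fg$, with eigenspaces $\fk_x$ and $\fp_x=T_xM$. The metric comes from an inner product on $\fg$ which is invariant under $G$ and the $\theta_x$, and we extend it bilinearly to $\fg^\CC$. Thus $TM$ is a subbundle of the trivial bundle $M\times\fg$. The trivial connection $d$, the Levi-Civita connection $\nabla$ and its curvature satisfy
\begin{equation}\label{eq:gauss}
d_XY=\nabla_XY+[X,Y],\qquad R(X,Y)Z=-[[X,Y],Z].
\end{equation}
Here and below, brackets are taken pointwise in $\fg^\CC$.

For an even-dimensional Euclidean space $E$, let $Z(E)$ be the set of orthogonal complex structures on $E$. We identify $j\in Z(E)$ with its $-\sqrt{-1}$ eigenspace $E^{0,1}_j$, which makes $Z(E)$ the projective manifold of maximal isotropic subspaces of $E^\CC$.

\begin{defn}
A maximal isotropic subspace $\fm\subset\fp_x^\CC$ is \emph{admissible} if $[[\fm,\fm],\fm]\subset\fm$. In this case $\fm+[\fm,\fm]$ is a subalgebra of $\fg^\CC$.
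\end{defn}

\begin{lem}\label{lem:strong}
An orthogonal almost complex structure on $M$ is integrable if and only if $\nabla_XY\in T^{0,1}$ for all sections $X,Y$ of $T^{0,1}$. In that case every $T^{0,1}_x$ is admissible.
\end{lem}

\begin{proof}
The first statement holds on any Riemannian manifold \cite[Lemmas~2.3 and~2.7, Theorem~2.8]{W}. It gives $R(T^{0,1},T^{0,1})T^{0,1}\subset T^{0,1}$, and the second follows from~\eqref{eq:gauss}.
\end{proof}

For the rest of this section we fix $x$ and omit it from the notation. If $\fb\subset\fg^\CC$ is a $\theta$-stable Borel subalgebra, then $\fh=\fb\cap\fg$ is a $\theta$-stable Cartan subalgebra, and we call the roots in $\fb$ positive. A root $\alpha$ is fixed by $\theta$ exactly when it vanishes on $\fh\cap\fp$, and then the root space $\fg_\alpha$ lies in $\fk^\CC$ or in $\fp^\CC$. We call $\alpha$ \emph{compact} if $\fg_\alpha\subset\fk^\CC$, and we call every other root, fixed or not, \emph{non-compact}.

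\begin{defn}
A parabolic subalgebra $\fq\subset\fg^\CC$ is \emph{adapted} if it is generated by a $\theta$-stable Borel subalgebra $\fb$ and the spaces $\fg_{-\alpha}$, for all compact simple roots $\alpha$. We then write $\fl=\fq\cap\fg$ and $\fq=\fl^\CC\oplus\fu$, with $\fu$ the sum of the remaining root spaces, and we set $\fa=\fl\cap\fp$.
\end{defn}

Such a $\fq$ is $\theta$-stable and $[\fl,\fl]\subset\fk$. Hence $\fa=\fh\cap\fp$ is central in $\fl$, and $\fb\cap\fp^\CC=\fa^\CC\oplus(\fu\cap\fp^\CC)$. The next two lemmas are a form of the description in \cite[Chapter~5]{BR} of the zero set of the Nijenhuis tensor on the twistor space. We give proofs because we need the precise statements.

\begin{lem}\label{lem:adapted}
Let $\fq$ be adapted, and let $\fu'$ be the subalgebra generated by the non-compact positive root spaces. For each $j\in Z(\fa)$ the subspace
\[
\fm_j=\fa_j^{0,1}\oplus(\fu\cap\fp^\CC)
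\]
is admissible. The subalgebra $\fs_j=\fm_j+[\fm_j,\fm_j]$ equals $\fa_j^{0,1}\oplus\fu'$, and its normalizer is $\fq$.
\end{lem}

\begin{proof}
The subspace $\fm_j$ is maximal isotropic. It is normalized by $\fq\cap\fk^\CC$, which contains $[\fm_j,\fm_j]$, so it is admissible.

Let $\alpha$ be positive and non-compact, and let $E\in\fg_\alpha$. If $\theta\alpha=\alpha$ then $E\in\fm_j$. Otherwise $\alpha$ is non-zero and imaginary on $\fa$, so $\alpha(H)\neq0$ for some $H\in\fa_j^{0,1}$. Then $\fs_j$ contains $E-\theta E$ and $[H,E-\theta E]=\alpha(H)(E+\theta E)$, hence $E$. Thus $\fs_j$ contains $\fa_j^{0,1}\oplus\fu'$. The latter is a subalgebra containing $\fm_j$, so the two are equal.

Now $\fs_j$ is normalized by $\fq\cap\fk^\CC$, by $\fa$ and by $\fu\cap\fp^\CC$, hence by $\fq$. A larger normalizer would contain $\fg_{-\alpha}$ for a non-compact simple root $\alpha$. This would give $\fg_{-\alpha}=[\fg_{-\alpha},[\fg_{-\alpha},\fg_\alpha]]\subset\fs_j\subset\fb$, which is false.
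\end{proof}

\begin{lem}\label{lem:admissible}
Every admissible subspace $\fm$ equals $\fm_j$ for a unique adapted $\fq$ and $j\in Z(\fa)$.
\end{lem}

\begin{proof}
Uniqueness follows from Lemma~\ref{lem:adapted}. Let $\fq_*=\fl_*^\CC\oplus\fu_*$, with $\fl_*=\fq_*\cap\fg$, be minimal among the $\theta$-stable parabolic subalgebras containing $\fm$, and put $\fp_*=\fl_*\cap\fp$. The space $\fu_*\cap\fp^\CC$ is orthogonal to $\fm$, so it lies in $\fm$. Therefore $\fm=\fm_*\oplus(\fu_*\cap\fp^\CC)$, where $\fm_*=\fm\cap\fl_*^\CC$ is isotropic of half the dimension of $\fp_*^\CC$, and $[[\fm_*,\fm_*],\fm_*]\subset\fm_*$.

By invariance of the inner product, the subalgebra $\fs_*=\fm_*+[\fm_*,\fm_*]$ is isotropic. The semisimple element $H$ of an $\mathfrak{sl}_2$-triple has $\langle H,H\rangle<0$, since on each simple ideal our form is a negative multiple of the Killing form. So $\fs_*$ is solvable, by Levi's theorem. Let $\Gamma$ be the Zariski closure of the group it generates in the adjoint group of $\fl_*^\CC$. This group is connected, solvable and $\theta$-stable.

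By a theorem of Borel and Tits~\cite{BT}, the normalizer of a non-trivial connected unipotent subgroup $U$ of a connected reductive group lies in a proper parabolic subgroup which is stable under all automorphisms preserving $U$. By minimality of $\fq_*$, the unipotent radical of $\Gamma$ is therefore trivial, and $\Gamma$ is a torus. So $\fm_*$ is abelian and acts semisimply on $\fl_*^\CC$. Its centralizer in $\fl_*^\CC$ is then $\theta$-stable and non-degenerate, and hence its centralizer in $\fp_*^\CC$ is non-degenerate. As the latter contains $\fm_*$, it is all of $\fp_*^\CC=\fm_*\oplus\overline{\fm}_*$. The same holds for $\overline{\fm}_*$, so $\fp_*$ is abelian.

By invariance again, $[\fl_*\cap\fk,\fp_*]=0$, so that $[\fl_*,\fl_*]\subset\fk$. Any Borel subalgebra inside $\fq_*$ is thus $\theta$-stable and contains $\fm$. So $\fq_*$ is a Borel subalgebra, and the adapted parabolic subalgebra defined by it has $\fa=\fp_*$ and $\fu\cap\fp^\CC=\fu_*\cap\fp^\CC$.
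\end{proof}

\section{The Gauss map}\label{sec:gauss}

Let $\fq$ be adapted at $o$. Its conjugacy class is a flag manifold $F=G/L$. The group $L$ is the centralizer of the element of $\fh$ dual to the sum of the roots in $\fu$, and this element lies in $\fk$. Hence $L$ and $L\cap K$ are connected and have maximal rank in $G$ and $K$, and $A=L/(L\cap K)$ is a torus with Lie algebra $\fa$. Let $P=G/(L\cap K)$ be the orbit of $(o,\fq)$ in $M\times F$, with projections
\[
\pi\colon P\to M,\qquad \rho\colon P\to F.
\]
The map $\rho$ is a principal $A$-bundle. All of these objects are products over the factors in~\eqref{eq:M}. Here $F_0$ is a point, $P_0=A_0=M_0$, and $\dim\fa_i=\rank G_i-\rank K_i$ for $i\geq1$.

A point $g\cdot(o,\fq)$ of $P$ over $x$ determines an orthogonal splitting
\begin{equation}\label{eq:split}
T_xM=\fa\oplus\cH,
\end{equation}
where $\fa$ is identified with $\Ad_g\fa$, and $\cH=\cH_1\oplus\dots\oplus\cH_r$ has the complex structure with $\cH^{0,1}=\Ad_g(\fu\cap\fp^\CC)$. These data do not depend on the choice of $g$. The map $d\pi$ sends the vector field on $P$ generated by $v\in\fa$ to $v\in T_xM$.

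For $y\in M$ let $C_y=\rho(\pi^{-1}(y))$. The fixed set of the holomorphic involution $\theta_o$ of $F$ has tangent space $\fk/(\fk\cap\fl)$ at $\fq$, and likewise at its other points, so its components are $K$-orbits. It follows that each $C_y$ is a complex submanifold, and that there are finitely many $K$-orbits of adapted subalgebras.

Let $J$ be an orthogonal almost complex structure such that every $T_x^{0,1}$ is admissible. By Lemma~\ref{lem:admissible}, the admissible subspaces at all points of $M$ form a finite disjoint union of compact sets $P\times Z(\fa)$. Since $M$ is connected, $J$ takes values in only one of them.

\begin{defn}
The \emph{Gauss map} of $J$ is the map $\Phi=(f,\tau)\colon M\to F\times Z(\fa)$, where $f(x)$ and $\tau(x)$ are the adapted subalgebra and the complex structure on $\fa$ that correspond to $T^{0,1}_x$. We write $\sigma(x)=(x,f(x))$ for the associated section of $\pi$.
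\end{defn}

The spaces $\fs_x=T_x^{0,1}+[T_x^{0,1},T_x^{0,1}]$ and their normalizers $f(x)$ have constant dimension, so they form smooth bundles and $\Phi$ is smooth. From now on, \eqref{eq:split} refers to the point $\sigma(x)$. The following is the analogue of \cite[Theorem~5.3]{W}.

\begin{thm}\label{thm:hol}
Such a structure $J$ is integrable if and only if $d\Phi$ is complex linear.
\end{thm}

\begin{proof}
Let $X,Y$ be sections of $T^{0,1}$. By~\eqref{eq:gauss}, $d_XY\in\fs$ if and only if $\nabla_XY\in T^{0,1}$. Since $d_X$ is a derivation of the bracket and $T^{0,1}$ generates $\fs$, Lemma~\ref{lem:strong} shows that $J$ is integrable if and only if $d_X\fs\subset\fs$ for all $X\in T^{0,1}$. This says that $x\mapsto\fs_x$ is a $J$-holomorphic map to a Grassmannian of $\fg^\CC$.

By Lemma~\ref{lem:adapted}, this map is the composite of $\Phi$ with the well defined holomorphic map $(\Ad_g\fq,j)\mapsto\Ad_g\fs_j$, where $g\in G^\CC$. So it is holomorphic if $\Phi$ is. Conversely, if $J$ is integrable then $\fs$ is a holomorphic subbundle, and so is its normalizer. Thus $f$ is holomorphic. Write locally $f(x)=\Ad_{g(x)}\fq$ with $g(x)\in G^\CC$ holomorphic. Then $\Ad_{g(x)}^{-1}\fs_x=\fa^{0,1}_{\tau(x)}\oplus\fu'$ is holomorphic in $x$, and so is $\tau$.
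\end{proof}

\section{Fibers of the Gauss map}\label{sec:fibers}

In this section and the next, $J$ is an orthogonal complex structure on $M$. On the six-sphere, the pullback of a K\"ahler form along the Gauss map is exact. The substitute for this fact is that, on the preimage of a cycle $C_y$, the class of the pullback comes from the flat factor.

\begin{thm}\label{thm:fibers}
There is a subtorus of $M_0$, with Lie algebra $V_0\subset\fa_0$, such that the subspace $V=V_0\oplus\fa_1\oplus\dots\oplus\fa_r$ of $\fa$ has the following properties:
\begin{itemize}\itemsep=0pt
\item[$(1)$] at every point $V$ is $J$-invariant and $V\subset\ker d\Phi$, with equality on a dense open set;
\item[$(2)$] the torus $\exp V\subset A$ preserves $\sigma(M)$, so it acts freely on $M$, and $\Phi$ is constant on its orbits.
\end{itemize}
\end{thm}

\begin{proof}
Let $\omega$ be a K\"ahler form on $F\times Z(\fa)$. We have $H^2(M;\R)=\bigoplus_i H^2(M_i;\R)$. Let $\beta$ be the constant $2$-form which represents the component of $[\Phi^*\omega]$ in $H^2(M_0;\R)$. We regard $\beta$ as a form on $A$, and let $V\subset\fa$ be its kernel. It contains $\fa_1,\dots,\fa_r$.

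Consider the map $M\times A\to M$ given by $(x,a)\mapsto\pi(\sigma(x)a)$, and let $y$ be a regular value. Then $(x,a)\mapsto\sigma(x)a$ is transverse to $\pi^{-1}(y)$. Applying $\rho$, we see that $f$ is transverse to $C_y$. So $f^{-1}(C_y)$ is a compact complex submanifold of real dimension $\dim A$, and it contains $y$. Let $Y$ be the component through $y$, and define $c\colon Y\to A$ by
\begin{equation}\label{eq:c}
\sigma(x)=(y,f(x))\,c(x).
\end{equation}
On $Y$ we have $x_0=y_0+c_0(x)$, and $x_i=y_i$ whenever $\fa_i=0$. If $i\geq1$ and $H^2(M_i;\R)\neq0$, then $M_i$ is Hermitian symmetric and $\fa_i=0$. Therefore
\begin{equation}\label{eq:class}
[\Phi^*\omega]\big|_Y=[c^*\beta].
\end{equation}

Let $k$ be the complex dimension of the irreducible variety $\Phi(Y)$, and write $\dim_\CC Y=k+l$. Over a connected Zariski open set of smooth points $b$ of $\Phi(Y)$, the map $\Phi|_Y$ is a submersion, and its fibers $Y_b$ are homologous. Fix such a point $b=(z,j)$. By~\eqref{eq:c}, we have $x=\pi((y,z)c(x))$ on $Y_b$. So $TY_b\subset\fa$, and $dc$ is the inclusion $TY_b\to\fa$. Hence $c$ embeds $Y_b$ as a complex submanifold of the complex torus $(A,j)$. Integrating along the fibers and using~\eqref{eq:class}, we obtain for every constant $2l$-form $\gamma$ on $A$
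\begin{equation}\label{eq:fubini}
\left(\int_{\Phi(Y)}\omega^k\right)\int_{c(Y_b)}\gamma=\int_Y\Phi^*\omega^k\wedge c^*\gamma=\deg(c)\int_A\beta^k\wedge\gamma.
\end{equation}

Take first $\gamma=\omega_j^l$, where $\omega_j$ is the flat K\"ahler form of $(A,j)$. The left side is positive, so $\deg(c)\neq0$ and $\beta^k\neq0$. In particular $c^*$ is injective on real cohomology. Since $\Phi^*\omega^{k+1}$ vanishes on $Y$, we get $\beta^{k+1}=0$. Thus $\beta$ has rank $2k$ and $\dim V=2l$.

We claim that $V$ is $j$-invariant and that $TY_b=V$. This is clear if $l=0$. Otherwise, the right side of~\eqref{eq:fubini} is a fixed non-zero multiple of $\gamma(v_1,\dots,v_{2l})$, for a basis $v_1,\dots,v_{2l}$ of $V$. The left side does not change when $\gamma$ is rotated by $\exp(tj)$, so $V$ is $j$-invariant. Now take $\gamma=\omega_j^{l-1}\wedge\omega'$, where $\omega'$ is the pullback of $\omega_j$ by the orthogonal projection onto $V^\perp$. The right side vanishes and the integrand on the left is non-negative. So $\omega'$ vanishes on $TY_b$, and the claim follows. Since $Y_b$ is compact, $\exp V$ is closed in $A$.

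Along $Y$ we have $\ker d\Phi\subset\ker df\subset TY$. We have thus shown that, on a dense subset of $Y$, the space $V$ is $J$-invariant and equal to $\ker d\Phi$. By continuity, $V$ is $J$-invariant and contained in $\ker d\Phi$ at $y$. Regular values are dense, so this holds everywhere. Equality holds at some point, hence on a dense open set, because $\Phi$ is holomorphic. This proves~(1).

For $v\in V$ we have $df(v)=0$, so $d\sigma(v)$ is tangent to an $A$-orbit. It projects to $v$, so it is the vector field generated by $v$. These fields are therefore tangent to $\sigma(M)$, and~(2) follows.
\end{proof}

Let $W$ be the orthogonal complement of $V_0$ in $\fa_0$. It is $J$-invariant, and it is the tangent space of the torus $B_0=M_0/\exp V_0$. Let $\Pi_0\colon M\to B_0$ be the projection. The last step of the next proof is the argument used for flat tori in \cite[Section~3]{WYZ2}.

\begin{prop}\label{prop:flat}
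The restriction of $J$ to $W$ is a constant $J_0\in Z(W)$.
\end{prop}

\begin{proof}
We may assume $W\neq0$. Let $X=M/\exp V$. On a dense set, the complex structure on $TM/V$ is induced by the invariant map $\Phi$. So it is invariant everywhere, and $X$ is a compact complex manifold. It has a generically finite holomorphic map to a projective manifold, so it is Moishezon. Hence $H^1(X;\CC)$ has a Hodge decomposition, and the Albanese map $X\to\Alb X$ is an isomorphism on $H_1(\,\cdot\,;\R)$, see \cite[\S9]{U}.

The fibers of $X\to B_0$ are complex submanifolds. Each is the quotient of $M_1\times\dots\times M_r$ by a free action of a torus, so it is compact and simply connected. The Albanese map therefore factors through a smooth map $\alpha\colon B_0\to\Alb X$ which is an isomorphism on $H_1(\,\cdot\,;\R)$, and hence surjective. A surjective holomorphic map is a submersion on a dense open set, so $d\alpha$ is invertible on a dense open subset of $B_0$. At $\Pi_0(x)$ it is complex linear for $\tau(x)|_W$. By continuity, $\tau|_W=j\circ\Pi_0$ for a map $j\colon B_0\to Z(W)$. This makes $B_0$ a complex manifold, say of dimension $n$, on which $j$ and $\alpha$ are holomorphic.

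As a smooth complex bundle, $TB_0$ is the pullback by $j$ of the universal quotient bundle, whose determinant is ample. So $c_1(B_0)=[j^*\omega']$ for a K\"ahler form $\omega'$ on $Z(W)$. On the other hand, the Jacobian of $\alpha$ is a non-zero holomorphic section of the canonical bundle, with divisor $D\geq0$. If $\gamma$ is the pullback of a K\"ahler form on $\Alb X$, then
\[
0\leq\int_{B_0}j^*\omega'\wedge\gamma^{n-1}=-\int_D\gamma^{n-1}\leq0.
\]
Since $\gamma$ is positive on a dense set, $j^*\omega'=0$ and $j$ is constant.
\end{proof}

\section{Irreducible factors}\label{sec:irr}

Let $i\geq1$. By a \emph{slice} in the direction of $M_i$ we mean a copy of $M_i$ obtained by fixing all other coordinates. On a slice, $\sigma_i$ is a section of $P_i\to M_i$.

\begin{lem}\label{lem:slice}
On each slice, $f_i$ is a principal $A_i$-bundle over a compact complex submanifold $B\subset F_i$. For every $y\in M_i$, the submanifolds $B$ and $C_y$ of $F_i$ meet transversally in a single point.
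\end{lem}

\begin{proof}
The torus $A_i$ acts only on the factor $P_i$. By Theorem~\ref{thm:fibers} it preserves $\sigma_i(M_i)$, so $\sigma_i(M_i)=\rho^{-1}(B)$ for a compact submanifold $B$. Its tangent spaces $df_i(\cH_i)$ are complex. The section $\rho^{-1}(B)$ meets $\pi^{-1}(y)$ transversally in one point, and applying $\rho$ gives the last statement.
\end{proof}

By Cartan's classification~\cite{He}, the outer irreducible spaces are the odd spheres $S^{2p+1}$ with $p\geq1$, the simple groups of rank at least two, and the spaces
\begin{gather}
\SU(n)/\SO(n)\ \ (n\geq3),\qquad \widetilde{\operatorname{Gr}}_{2p+1}(\R^{2p+2q+2})\ \ (p,q\geq1),\qquad E_6/(\Sp(4)/\pm1),\label{eq:list1}\\
\SU(2n)/\Sp(n)\ \ (n\geq3),\qquad E_6/F_4.\label{eq:list2}
\end{gather}
Here $\widetilde{\operatorname{Gr}}$ is the oriented Grassmannian. For an outer space, $\theta$ acts on the simple roots of a $\theta$-stable Borel subalgebra by a non-trivial symmetry of the Dynkin diagram. For the spheres and the spaces~\eqref{eq:list2}, every fixed root is compact. Indeed, $\fa$ and the roots that are not fixed already contribute $1+2p$, $(n-1)+2n(n-1)$ and $2+24$ to $\dim\fp$, and these are the dimensions of the spaces.

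\begin{prop}\label{prop:list}
Each $M_i$ with $i\geq1$ is a Hermitian symmetric space, an odd sphere or a simple group. In the first case $J$ restricts to an invariant complex structure on each slice.
\end{prop}

\begin{proof}
If $M_i$ is inner then $\fa_i=0$, so the slices are complex submanifolds, and the theorem of~\cite{BMGR} stated in the introduction applies. It remains to exclude~\eqref{eq:list1} and~\eqref{eq:list2}. We show that for these spaces $P_i\to M_i$ has no continuous section. Write $N=M_i$ and omit the index elsewhere.

Since $P$ is a torus bundle over $F$, the group $\pi_2(P)$ embeds in the free abelian group $\pi_2(F)=H_2(F;\Z)$. A section embeds $\pi_2(N)=\pi_1(K)$ in $\pi_2(P)$. This excludes~\eqref{eq:list1}, where $\pi_1(K)=\Z/2$.

The spaces~\eqref{eq:list2} are $2$-connected. A section reduces the $K$-bundle $G\to N$ to $L\cap K$. As torus bundles on $N$ are trivial, it reduces further to $L'=[L,L]$. So the boundary map $\pi_k(N)\to\pi_{k-1}(K)$ factors through the boundary map $\partial\colon\pi_k(N)\to\pi_{k-1}(L')$ of the reduced bundle. The group $L'$ is simply connected, and its simple roots are those fixed by $\theta$.

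For $N=\SU(2n)/\Sp(n)$ we have $L'=S^3$. Since $\pi_4(\SU(2n))=0$, the map $\pi_5(N)\to\pi_4(\Sp(n))=\Z/2$ is onto. So some $\iota\in\pi_5(N)$ has $\partial\iota=\eta$, the generator of $\pi_4(S^3)$. If $\nu\colon S^7\to S^4$ is the Hopf map, then
\[
\partial(\iota\circ\Sigma\nu)=\eta\circ\nu,
\]
which is the non-zero element of $\pi_7(S^3)$, see \cite[Proposition~5.8 and~(5.9)]{To}. But $\iota\circ\Sigma\nu$ lies in $\pi_8(N)$. For $n\geq3$ this is the stable group $\pi_8(\SU/\Sp)$, which is zero by Bott periodicity.

For $N=E_6/F_4$ we have $L'=\SU(3)$. The fixed roots form a system of type $D_4$, in which all subsystems of type $A_2$ are conjugate. So $L'\to K$ factors as
\[
\SU(3)\to G_2\to\operatorname{Spin}(8)\to F_4,
\]
where $G_2/\SU(3)=S^6$. We use the groups $\pi_7(\SU(3))=0$ from~\cite{MT}, $\pi_8(G_2)=\pi_8(F_4)=\Z/2$ from~\cite{Mi}, and $\pi_8(E_6)=0$ from~\cite{BS}. The map $\pi_8(G_2)\to\pi_8(S^6)=\Z/2$ is onto, hence injective, so $\pi_8(\SU(3))\to\pi_8(G_2)$ is zero. Then $\pi_9(N)\to\pi_8(F_4)=\Z/2$ is zero, although it is onto because $\pi_8(E_6)=0$.
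\end{proof}

We now describe $P$ for the three remaining kinds of space $N$. If $N$ is Hermitian symmetric with an invariant complex structure, then $\fq=\fk^\CC\oplus T^{0,1}$ and $P=F=N$. If $N=S^{2p+1}\subset\R^{2p+2}$, then $[\fl,\fl]$ has type $A_{p-1}$. So $F$ is the manifold of isotropic $p$-planes $U\subset\CC^{2p+2}$, with $P=\{(x,U)\mid U\perp x\}$ and $\cH^{0,1}=U$. If $N$ is a group then no root is fixed. So $F=\cB\times\cB$, where $\cB$ is the full flag manifold of $N$, and $P=\{(x,(x\cdot b,b))\}$.

\begin{defn}\label{defn:standard}
A \emph{standard family} for $N$ consists of the manifold $F$ just described, a holomorphic submersion $\kappa\colon F\to S$, and a map $e\colon N\times S\to F$, of one of the following kinds.
\begin{itemize}\itemsep=0pt
\item[(a)] $N$ is Hermitian symmetric, $S$ is a point, and $e$ is the identity.
\item[(b)] $N=S^{2p+1}$, $S$ is one of the two components of $Z(\R^{2p+2})$, $\kappa(U)$ is the unique $\Lambda\in S$ containing $U$, and $e(x,\Lambda)=\Lambda\cap x^\perp$.
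\item[(c)] $N$ is a group and $S=\cB$. Either $\kappa$ is the second projection and $e(x,b)=(x\cdot b,b)$, or $\kappa$ is the first projection and $e(x,b)=(b,x^{-1}\cdot b)$.
\end{itemize}
\end{defn}

In each case $\kappa(e(x,s))=s$, the map $(x,s)\mapsto(x,e(x,s))$ is a diffeomorphism $N\times S\to P$, and $e$ is holomorphic in $s$. For fixed $s$, the map $e(\cdot,s)\colon N\to\kappa^{-1}(s)$ is a principal torus bundle with vertical space $\fa$. It is the identity, a Hopf fibration, or the quotient by a maximal torus. Its differential is complex linear on $\cH$. To see this, note that $TF=\fk/(\fk\cap\fl)\oplus\cH$ has $(0,1)$-space $\fu$, so the projection $TF\to\cH$ is complex linear. The differential is the inverse of the restriction of this projection to $T\kappa^{-1}(s)$.

To treat groups we need a lemma, which is closely related to Kumar's theorem~\cite{Ku} on maps from partial to full flag manifolds.

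\begin{lem}\label{lem:flag}
Let $N\to B$ be a principal torus bundle, where $N$ is a compact simply connected simple group and $B$ is a K\"ahler manifold. Then the subspace $\chi^*H^2(\cB';\R)\subset H^2(B;\R)$ is the same for all non-constant holomorphic maps $\chi$ from $B$ to full flag manifolds $\cB'$. In particular, every non-constant holomorphic map $\cB\to\cB'$ is finite.
\end{lem}

\begin{proof}
Consider the spectral sequence of the classifying map of the bundle, whose homotopy fiber is $N$. Since $N$ is $2$-connected with $b_3=1$, it shows that the Chern classes of the bundle form a basis of $H^2(B;\R)$, and that the kernel of $\operatorname{Sym}^2H^2(B;\R)\to H^4(B;\R)$ has dimension at most one.

A basis $\lambda_1,\dots,\lambda_m$ of $H^2(\cB';\R)$ which is orthonormal for the Killing form satisfies $\sum\lambda_k^2=0$. So the tensor $\sum\chi^*\lambda_k\otimes\chi^*\lambda_k$ lies in this kernel. It is non-zero, because $\chi$ pulls a K\"ahler class back to a non-zero class. As a map $H^2(B;\R)^*\to H^2(B;\R)$ it has image $\chi^*H^2(\cB';\R)$, which proves the first statement.

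If $\chi^*$ is onto $H^2(B;\R)$, then a K\"ahler class of $B$ is a pullback, so $\chi$ is finite. For $B=\cB$ this is always so, by comparison with the identity map.
\end{proof}

\begin{prop}\label{prop:standard}
For each $i\geq1$ there is a standard family $(\kappa_i,e_i)$ for $M_i$ such that
\[
f_i(x)=e_i(x_i,\varphi_i(x)),
\]
where the holomorphic map $\varphi_i=\kappa_i\circ f_i\colon M\to S_i$ is independent of $x_i$.
\end{prop}

\begin{proof}
The Hermitian case follows from Proposition~\ref{prop:list}. In the other cases there are two choices of $\kappa$. Let $B$ be as in Lemma~\ref{lem:slice}, so that $B\cdot C_y=1$. We will show that one of the two maps $\kappa$ is constant on $B$. They cannot both be, since together they separate the points of $F_i$. Being constant is a closed condition on the slice, so by connectedness the same choice works for all slices.

Suppose $M_i=S^{2p+1}$. Let $U$ be the tautological bundle on $B$, and let $\Lambda^\pm$ be the two maximal isotropic bundles containing it. The line bundles $\Lambda^\pm/U$ are dual to each other, and $S^{2p+1}\to B$ is the circle bundle of either. By the Gysin sequence, their Chern classes are non-zero and span $H^2(B;\R)\cong\R$. So for one choice $\Lambda=\Lambda^\pm$, the class $\xi=c_1(\Lambda/U)$ is a K\"ahler class. The cycle $C_y$ is the transverse zero set of the section $\langle y,\cdot\rangle$ of $U^*$ over $F_i$. Since $c(\Lambda^*)=(1-\xi)\,c(U^*)$, we obtain
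\[
1=\int_Bc_p(U^*)=\int_B\xi^p+\sum_{k=1}^p\int_Bc_k(\Lambda^*)\,\xi^{p-k}.
\]
The first term on the right is a positive integer. The others are non-negative, because $\Lambda^*$ is globally generated. So $\int_Bc_1(\Lambda^*)\,\xi^{p-1}=0$, and $\Lambda$ is constant on $B$.

Suppose $M_i$ is a group. Then $B\subset\cB\times\cB$ has the same dimension as $\cB$. Assume that both projections $\chi_1,\chi_2\colon B\to\cB$ are non-constant. The bundle $M_i\to B$ is restricted from $F_i$, and its Chern classes span $H^2(B;\R)$. So the images of $\chi_1^*$ and $\chi_2^*$ together span $H^2(B;\R)$. By Lemma~\ref{lem:flag} these images are equal, so both $\chi_k^*$ are onto, and both $\chi_k$ are finite. The cycle $C_y$ is homologous to the diagonal, whose class is the sum of the products of dual Schubert classes. Each such product has non-negative intersection with $B$, because $\cB\times\cB$ is homogeneous. The two extreme terms give
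\[
1=B\cdot C_y\geq\deg\chi_1+\deg\chi_2\geq2,
\]
a contradiction.
\end{proof}

\section{Towers}\label{sec:towers}

We can now describe the structures that occur.

\begin{defn}\label{defn:tower}
Suppose that each of $M_1,\dots,M_r$ is a Hermitian symmetric space, an odd sphere or a simple group, and choose a standard family for each. Make the following further choices.
\begin{itemize}\itemsep=0pt
\item[(1)] A subtorus of $M_0$, with Lie algebra $V_0$, and an orthogonal complex structure $J_0$ on $W=V_0^\perp\subset\fa_0$. Let $\Pi_0\colon M\to B_0$ be the projection to the complex torus $M_0/\exp V_0$.
\item[(2)] For $i=1,\dots,r$ in turn, a holomorphic map $\phi_i\colon B_{i-1}\to S_i$. Put
\[
B_i=\{(b,z)\in B_{i-1}\times F_i\mid\kappa_i(z)=\phi_i(b)\},\qquad f_i(x)=e_i\big(x_i,\phi_i(\Pi_{i-1}(x))\big),
\]
and $\Pi_i=(\Pi_{i-1},f_i)\colon M\to B_i$.
\item[(3)] A holomorphic map $\psi\colon B_r\to Z(V)$, where $V=V_0\oplus\fa_1\oplus\dots\oplus\fa_r$.
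\end{itemize}
By~\eqref{eq:split}, the points $(x_i,f_i(x))\in P_i$ determine a splitting
\[
T_xM=W\oplus\cH_1\oplus\dots\oplus\cH_r\oplus V.
\]
The \emph{tower structure} with these data is the orthogonal almost complex structure which is $J_0$ on $W$, the given complex structure on each $\cH_i$, and $\psi(\Pi_r(x))$ on $V$.
\end{defn}

Each $B_i$ is a holomorphic bundle of flag manifolds over $B_{i-1}$. Each $\Pi_i$ is a surjective submersion with connected fibers, and
\begin{equation}\label{eq:ker}
\ker d\Pi_i=V\oplus\cH_{i+1}\oplus\dots\oplus\cH_r.
\end{equation}

\begin{thm}\label{thm:main}
Let $M$ be a Riemannian product of a flat torus and simply connected irreducible symmetric spaces $M_1,\dots,M_r$ of compact type. An orthogonal almost complex structure on $M$ is integrable if and only if each $M_i$ is a Hermitian symmetric space, an odd sphere or a simple group, and the structure is a tower structure for some ordering of $M_1,\dots,M_r$.
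\end{thm}

The ordering is supplied by the following lemma.

\begin{lem}\label{lem:order}
For an orthogonal complex structure on $M$, the factors $M_1,\dots,M_r$ can be ordered so that each map $\varphi_i$ of Proposition~\ref{prop:standard} is independent of $x_i,\dots,x_r$.
\end{lem}

\begin{proof}
Let $k,l\geq1$. On a slice in the direction of $M_k$, the map $\varphi_k$ has a constant value $s$. By Theorem~\ref{thm:fibers}, $\varphi_l$ factors there through a holomorphic map $\kappa_k^{-1}(s)\to S_l$. Let $n=\dim_\CC\kappa_k^{-1}(s)$, and let $\omega_l$ and $\omega_k$ be K\"ahler forms on $S_l$ and $F_k$. This map is constant if and only if
\[
\int_{\kappa_k^{-1}(s)}\varphi_l^*\omega_l\wedge\omega_k^{n-1}=0.
\]
The left side is the integral of a closed form over a fiber of the bundle $M/A_k\to\prod_{m\neq k}M_m$, so it is independent of the slice. Thus $\varphi_l$ is constant on all slices in the direction of $M_k$ or on none of them. In the second case we draw an arrow $k\to l$. There is no arrow $k\to k$, and we must show that there is no directed cycle.

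Suppose there is one, and take a shortest. No arrow ends at a Hermitian factor, so all vertices of the cycle are spheres or groups. We claim that it has an arrow $k\to l$ for which the maps $\kappa_k^{-1}(s)\to S_l$ are finite. If some vertex $k$ is a sphere, take the arrow leaving it, since $\kappa_k^{-1}(s)$ is a projective space. If all vertices are groups, any arrow will do, by Lemma~\ref{lem:flag}.

Let $i\to k$ be the preceding arrow. There is no arrow $i\to l$, for either $i=l$ or such an arrow would shorten the cycle. Fix all coordinates except $x_i$ and $x_k$. Then $s=\varphi_k$ is a non-constant function of $x_i$ alone, and $\varphi_l$ is a function of $x_k$ alone. A finite map is generically an immersion. So for every value $s$ that occurs, the vertical space of $e_k(\cdot,s)$ equals $\ker d\varphi_l$ on a dense open subset of $M_k$. Hence all these fibrations have the same vertical distribution.

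For a sphere, this distribution determines $s\in Z(\R^{2p+2})$ up to sign. For a group, it determines the maximal torus fixing $s\in\cB$. In both cases there are finitely many possible $s$. Since $M_i$ is connected, $s$ is constant, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $J$ be a tower structure. Then $d\Pi_0$ is complex linear. If $d\Pi_{i-1}$ is complex linear, then so is $df_i$. Indeed, $e_i$ is holomorphic in its second variable, and its derivative in the first variable is the projection $TM\to\cH_i$ followed by a complex linear map. By induction $d\Pi_r$ is complex linear. By Lemma~\ref{lem:adapted}, each $T^{0,1}_x$ is admissible, and the Gauss map is
\[
\Phi=\big(f_1,\dots,f_r,\ J_0\oplus(\psi\circ\Pi_r)\big).
\]
This is the composite of $\Pi_r$ with a holomorphic map, so $J$ is integrable by Theorem~\ref{thm:hol}.

Conversely, let $J$ be integrable. Proposition~\ref{prop:list} gives the list of factors. Theorem~\ref{thm:fibers} and Proposition~\ref{prop:flat} give $V_0$ and $J_0$, and show that $\Pi_0$ is holomorphic. Proposition~\ref{prop:standard} gives the standard families, which we order as in Lemma~\ref{lem:order}. Suppose that $\phi_1,\dots,\phi_{i-1}$ have been found so that $\Pi_{i-1}=(\Pi_0,f_1,\dots,f_{i-1})$, where $f$ comes from the Gauss map of $J$. Then $\Pi_{i-1}$ is a holomorphic submersion with connected fibers. The differential of $\varphi_i$ vanishes on $V$ and on $\cH_i,\dots,\cH_r$. So by~\eqref{eq:ker}, $\varphi_i=\phi_i\circ\Pi_{i-1}$ for a holomorphic map $\phi_i$, and the induction continues. Finally $d\tau$ vanishes on $V=\ker d\Pi_r$, so $\tau|_V=\psi\circ\Pi_r$ with $\psi$ holomorphic. Thus $J$ is the tower structure with these data.
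\end{proof}

\begin{cor}\label{cor:exist}
A compact connected symmetric space has a finite cover with an orthogonal complex structure if and only if its dimension is even and each non-flat irreducible factor of its universal cover is a Hermitian symmetric space, an odd sphere or a simple group.
\end{cor}

\begin{proof}
Any finite cover is in turn finitely covered by a product~\eqref{eq:M}, so the conditions are necessary. For the converse, take $V_0=\fa_0$ and constant maps $\phi_i$ and $\psi$.
\end{proof}

For a simple group there is no room for a non-constant $\psi$. We show this by the Chern class argument that Tango~\cite{Ta} used for maps from projective spaces to Grassmannians.

\begin{cor}\label{cor:group}
On a compact connected simple Lie group with a bi-invariant metric, every orthogonal complex structure is left invariant or right invariant.
\end{cor}

\begin{proof}
We may assume that the group is simply connected, of even rank $n$. In Definition~\ref{defn:tower}, $B_0$ is a point and $B_1=\cB$. The map $f_1$ is equivariant for left or for right translations, so it suffices to show that $\psi\colon\cB\to Z(\R^n)$ is constant. Let $E$ be the pullback of the tautological bundle. It has rank $n/2$, and $c(E)\,c(E^*)=1$ because $\CC^n/E\cong E^*$.

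By Borel's theorem, $H^*(\cB;\CC)$ is the ring of polynomials on the Cartan subalgebra modulo the Weyl invariants of positive degree. Let $h\geq n+1$ be the Coxeter number. There is a plane meeting the open Weyl chamber on which a Coxeter element acts as the rotation through $2\pi/h$, see \cite[\S3.17]{Hu}. So this element has an eigenvector $v$ with eigenvalue $\exp(2\pi\sqrt{-1}/h)$ and with $\operatorname{Re}v$ in the open chamber. Invariants of positive degree less than $h$ vanish at $v$. Evaluation at $tv$ therefore defines a graded homomorphism
\[
H^*(\cB;\CC)\to\CC[t]/(t^{n+1}).
\]
The images of $c(E)$ and $c(E^*)$ are polynomials of degree at most $n/2$. Their product is then $1$ in $\CC[t]$, so both are constant. Thus $c_1(E^*)$, viewed as a weight, vanishes at $v$ and at $\operatorname{Re}v$. This weight is dominant, because $E^*$ is globally generated. So it is zero, and $\psi$ is constant.
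\end{proof}

The smallest non-simple case already behaves differently.

\begin{cor}\label{cor:spheres}
Let $p,q\geq1$. Up to exchanging the factors, the orthogonal complex structures on a product of round spheres $S^{2p+1}\times S^{2q+1}$ are the following. Choose $I\in Z(\R^{2p+2})$, with projective space $\CP^p$, and a holomorphic map $\phi\colon\CP^p\to Z(\R^{2q+2})$. At $(x,y)$ put $I'=\phi([x])$. Then $J$ equals $I$ on $\{x,Ix\}^\perp$, equals $I'$ on $\{y,I'y\}^\perp$, and sends $Ix/\|x\|$ to $\pm I'y/\|y\|$, with a fixed sign.
\end{cor}

\begin{proof}
Here $B_0$ is a point, $B_1=\CP^p$, and $Z(V)=Z(\R^2)$ consists of two points.
\end{proof}

\begin{ex}
Constant maps $\phi$ give Calabi--Eckmann structures. If $p\leq q$ there are always others. Each hyperplane of the maximal isotropic subspace defined by $I$ lies in exactly one other maximal isotropic subspace, and this embeds $\CP^p$ in $Z(\R^{2p+2})\subset Z(\R^{2q+2})$. We may compose this embedding with any holomorphic self-map of $\CP^p$. For fixed $I$ and sign, different maps $\phi$ give different $J$. So the orthogonal complex structures come in families of arbitrarily large dimension. For $p=q=1$ we have one for each holomorphic map $\CP^1\to\CP^1$.
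\end{ex}

We end by comparing Theorem~\ref{thm:main} with the flat case. For $r=0$ the only data are $V_0$, $J_0$ and $\psi$, and we recover the description of orthogonal complex structures on flat tori in~\cite{WYZ2}. By Bieberbach's theorem that description covers all compact flat manifolds. In contrast, a compact locally symmetric space of non-negative curvature need not be finitely covered by a symmetric space, as the mapping torus of an irrational rotation of $S^3$ shows. Our results do not address such spaces.

\begin{thebibliography}{99}
\footnotesize\itemsep=0pt

\bibitem{Bl} Blanchard A., Recherche de structures analytiques complexes sur certaines vari\'et\'es, \emph{C.~R. Acad. Sci. Paris} \textbf{236} (1953), 657--659.

\bibitem{BT} Borel A., Tits J., \'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs.~I, \emph{Invent. Math.} \textbf{12} (1971), 95--104.

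\bibitem{BSV} Borisov L., Salamon S., Viaclovsky J., Twistor geometry and warped product orthogonal complex structures, \emph{Duke Math.~J.} \textbf{156} (2011), 125--166.

\bibitem{BS} Bott R., Samelson H., Applications of the theory of Morse to symmetric spaces, \emph{Amer.~J. Math.} \textbf{80} (1958), 964--1029.

\bibitem{BMGR} Burstall F., Mu\v{s}karov O., Grantcharov G., Rawnsley J., Hermitian structures on Hermitian symmetric spaces, \emph{J.~Geom. Phys.} \textbf{10} (1993), 245--249.

\bibitem{BR} Burstall F., Rawnsley J., Twistor theory for Riemannian symmetric spaces, \emph{Lecture Notes in Math.}, Vol.~1424, Springer, Berlin, 1990.

\bibitem{CE} Calabi E., Eckmann B., A class of compact, complex manifolds which are not algebraic, \emph{Ann. of Math.} \textbf{58} (1953), 494--500.

\bibitem{He} Helgason S., Differential geometry, Lie groups, and symmetric spaces, Academic Press, New York, 1978.

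\bibitem{Hu} Humphreys J.E., Reflection groups and Coxeter groups, Cambridge University Press, Cambridge, 1990.

\bibitem{Kh} Khan G., On the Hermitian geometry of $k$-Gauduchon orthogonal complex structures, arXiv:1811.01037.

\bibitem{KYZ} Khan G., Yang B., Zheng F., The set of all orthogonal complex structures on the flat $6$-tori, \emph{Adv. Math.} \textbf{319} (2017), 451--471, arXiv:1604.05745.

\bibitem{Ku} Kumar S., Nonexistence of regular maps between homogeneous projective varieties, arXiv:2307.07018.

\bibitem{L} LeBrun C., Orthogonal complex structures on $S^6$, \emph{Proc. Amer. Math. Soc.} \textbf{101} (1987), 136--138.

\bibitem{Mi} Mimura M., The homotopy groups of Lie groups of low rank, \emph{J.~Math. Kyoto Univ.} \textbf{6} (1967), 131--176.

\bibitem{MT} Mimura M., Toda H., Homotopy groups of $\SU(3)$, $\SU(4)$ and $\Sp(2)$, \emph{J.~Math. Kyoto Univ.} \textbf{3} (1964), 217--250.

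\bibitem{Sal} Salamon S., Orthogonal complex structures, in Differential Geometry and Applications (Brno, 1995), Masaryk University, Brno, 1996, 103--117.

\bibitem{Sam} Samelson H., A class of complex-analytic manifolds, \emph{Portugal. Math.} \textbf{12} (1953), 129--132.

\bibitem{Ta} Tango H., On $(n-1)$-dimensional projective spaces contained in the Grassmann variety $\operatorname{Gr}(n,1)$, \emph{J.~Math. Kyoto Univ.} \textbf{14} (1974), 415--460.

\bibitem{To} Toda H., Composition methods in homotopy groups of spheres, \emph{Ann. of Math. Stud.}, Vol.~49, Princeton University Press, Princeton, 1962.

\bibitem{U} Ueno K., Classification theory of algebraic varieties and compact complex spaces, \emph{Lecture Notes in Math.}, Vol.~439, Springer, Berlin, 1975.

\bibitem{WYZ1} Wang Q., Yang B., Zheng F., On Bismut flat manifolds, \emph{Trans. Amer. Math. Soc.} \textbf{373} (2020), 5747--5772, arXiv:1603.07058.

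\bibitem{WYZ2} Wang Q., Yau S.-T., Zheng F., Orthogonal complex structures on flat tori, arXiv:2609.08238.

\bibitem{W} Wilson S.O., Results concerning almost complex structures on the six-sphere, \emph{SIGMA} \textbf{14} (2018), 034, arXiv:1610.09620.

\end{thebibliography}

\end{document}
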